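# The Möbius function is orthogonal to low-degree polynomials in the binary digits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a prime $p$. We prove that the Möbius function on the $N$-bit integers is asymptotically orthogonal to every polynomial over $\mathbb F_p$ of degree $N^{o(1)}$ in the binary digits, and hence to every function in $\mathsf{AC}^0[p]$. This proves two conjectures in Kalai's programme on Möbius randomness. More generally, a bounded multiplicative function that correlates with such a polynomial must correlate with some $\chi(n)n^{it}$, where the modulus of $\chi$ has no prime factors other than $2$ and $p$.

## 1. Introduction

Fix a prime $p$. For $F:\{0,1\}^N\to\{0,1\}$, let $\deg_pF$ be the degree of its multilinear representation over $\mathbb F_p$. For $n\in\mathbb Z$, let $F(n)$ be the value of $F$ at the binary digits of $n\bmod 2^N$. An $\mathsf{AC}^0[p]$ circuit is a bounded-depth circuit with NOT gates and unbounded fan-in AND, OR and $\mathrm{MOD}_p$ gates.

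### Previous work

The Thue–Morse and Rudin–Shapiro sequences come from particular digital polynomials of degrees 1 and 2. Mauduit and Rivat [MR1, MR2] proved prime number theorems for both. Mérai [Me] proved an analogue for the Rudin–Shapiro function over $\mathbb F_q[t]$. Over function fields, Möbius orthogonality is known for all polynomial phases of fixed degree less than the characteristic [BL, Mei, FF].

Over the integers, Kalai proposed studying Möbius orthogonality for whole complexity classes. Kalai, Kumar and Volk [KKV, Conjectures 1.6 and 1.7] record two open conjectures:

* $\mu$ is orthogonal to polynomial-size $\mathsf{AC}^0[p]$ circuits.
* $\mu$ is orthogonal to all $F$ with $\deg_pF\le(\log N)^{O(1)}$.

Orthogonality was previously known for:

* circuits without $\mathrm{MOD}_p$ gates (Green [G]);
* linear polynomials over $\mathbb F_2$ (Bourgain [B]);
* the Rudin–Shapiro polynomial (Tao, see [KKV], and [MR2]);
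* automatic sequences (Müllner [Mü]) and phases in which only nearby digits interact (Konieczny [Ko]);
* polynomials over $\mathbb F_2$ computed with at most $\varepsilon N$ multiplication gates, for a small constant $\varepsilon$, and the determinant [KKV].

To our knowledge, even the case of a general quadratic polynomial over $\mathbb F_2$ was open.

### Results

We prove both conjectures, in a larger range of degrees.

**Theorem 1.** *For every prime $p$ and $\delta>0$ there are $c>0$ and $N_0$ with the following property. Let $N\ge N_0$, $2^{N-1}\le X\le2^N$, and let $F:\{0,1\}^N\to\{0,1\}$ satisfy $\deg_pF\le N^c$. Let $f$ be the Möbius function, the Liouville function, or (if $X$ is prime) the Legendre symbol modulo $X$. Then*
$$\Big|\sum_{n\le X}f(n)F(n)\Big|\le\delta X.$$

**Corollary 2.** *With $f$ and $X$ as above and $N\to\infty$, we have $\sum_{n\le X}f(n)\Psi(n)=o(X)$ for each of the following functions $\Psi$ of the digits.*

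1. *$\Psi=e^{2\pi iQ/p}$, where $Q$ is a polynomial over $\mathbb F_p$ of degree $N^{o(1)}$.*
2. *$\Psi=(-1)^C$, where $C$ is an $\mathsf{AC}^0[p]$ circuit of size $\exp(N^{o(1)})$.*
3. *$\Psi=(-1)^Q$, where $Q$ is computed by a bounded-depth algebraic formula over $\mathbb Z$ of size $\exp(N^{o(1)})$.*
4. *$\Psi=(-1)^Q$, where $Q$ is a multilinear integer polynomial whose partial derivatives of all orders span a space of dimension $\exp(N^{o(1)})$.*

Parts 3 and 4 answer two further conjectures in [KKV]. Theorem 1 follows from an inverse theorem for all bounded multiplicative functions.

**Theorem 3.** *For every prime $p$ and $\delta>0$ there are $c,\eta>0$ and $N_0$ with the following property. Let $N,X,F$ be as in Theorem 1. Let $f$ be multiplicative with $|f|\le1$, and suppose $|\sum_{n\le X}f(n)F(n)|\ge\delta X$. Then*
$$\Big|\sum_{n\le X'}f(n)\overline{\chi(n)}\,n^{-it}\Big|\ge\eta X'$$
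*for some $X'\in[X^{0.9},3X]$, some $|t|\le X$, and some Dirichlet character $\chi$ whose modulus is at most $\exp(N^{1/10})$ and has no prime factors other than $2$ and $p$. If $f$ is real-valued, one can take $t=0$ and $\chi$ real of modulus $8p$.*

These obstructions do occur, since low-degree polynomials can read the lowest digits, the highest digits, and the residue modulo $p$. Our results are qualitative and concern multiplicative functions. They do not recover the power savings for primes in [MR1, MR2, Me].

### Outline

We use a robust notion of degree, $\Delta$, defined through Hilbert functions in the spirit of Smolensky [S2]. Consider a function on a cube $n+\sum_iy_ih_i$ with $y\in\{0,1\}^K$. We prove three facts about the average of $\Delta$ over $n$.

* It is subadditive in the direction vector $(h_i)$, after passing to a subcube (Lemma 5).
* If it is small for a constant vector $(w,\dots,w)$, then the function is almost periodic (Lemma 6).
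* For a function of low degree, it barely changes when $n$ is restricted to multiples of a prime (via Lemma 7).

Suppose a low-degree function is almost invariant under ratios of large primes. Then $\Delta$ is small in many directions, and boundedly many of these directions add up to a constant vector. So the function is almost periodic (Section 4). An energy decrement argument produces such a function from any correlation with a multiplicative function (Section 5). A theorem on multiplicative functions in short progressions finishes the proof.

### Notation and quoted results

We write $\mathbb F=\overline{\mathbb F}_p$ and $\mathbb D=\{z\in\mathbb C:|z|\le1\}$. The symbol $\mathbb E_{n\le Y}$ denotes the average over positive integers $n\le Y$. The letter $b$ always denotes a prime.

We use the prime number theorem in fixed progressions with its classical error term, the Pólya–Vinogradov inequality, and the following four results.

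**(RS)** [R, S1] Let $C$ be an $\mathsf{AC}^0[p]$ circuit of size $S$ and depth $k$, and let $0<\theta\le\frac12$. There is a random Boolean function $R$ with $\deg_pR\le O_p(\log(S/\theta))^k$ such that $\Pr[R(z)\ne C(z)]\le\theta$ for every input $z$.

**(E)** (The dual Turán–Kubilius inequality, [E, Chapter 4].) If $|a(n)|\le1$ for all $n$, then
$$\sum_{b\le\sqrt Y}\frac1b\,\big|\mathbb E_{n\le Y/b}\,a(bn)-\mathbb E_{n\le Y}\,a(n)\big|^2\ll1 .$$

**(S)** [MV, Corollary 3.14] For $k\ge1$ and $H\ge2$, an interval of length $H$ contains $\ll\frac{k}{\varphi(k)}\frac H{\log^2H}$ primes $b$ with $b+k$ prime.

**(KMT)** (A special case of [KMT, Theorem 1.5 and Corollary 1.6].) Let $Y,U\to\infty$. Let $q$ have at most two distinct prime factors, and suppose $h=qU=Y^{o(1)}$. For every multiplicative $f$ with $|f|\le1$ there are $\chi\bmod q$ and $|t|\le Y$ such that
$$\int_Y^{2Y}\sum_{\substack{a\bmod q\\(a,q)=1}}\Big|\sum_{\substack{x<n\le x+h\\ n\equiv a\ (q)}}f(n)-\frac{\chi(a)}{\varphi(q)}\,\mathfrak m\int_x^{x+h}v^{it}\,dv\Big|^2dx=o(\varphi(q)YU^2),$$
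uniformly in $f$. Here $\mathfrak m=\frac1{3Y}\sum_{n\le3Y}f(n)\overline{\chi(n)}n^{-it}$. If $f$ is real-valued, one can take $t=0$, and the main term can be omitted unless $\chi$ is real.

## 2. Robust degree

Let $\Omega$ be a finite set, $Z\subseteq\Omega$, and $W$ a subspace of $\mathbb F^\Omega$. Put
$$e_Z(W)=\dim W|_Z+\dim W|_{\Omega\setminus Z}-\dim W .$$
The following properties are immediate.

* We have $0\le e_Z(W)\le\min(\dim W,\ |\Omega|-\dim W)$.
* If $W$ is an ideal of the ring $\mathbb F^\Omega$, then $e_Z(W)=0$.
* Adding a point to $Z$ changes $e_Z(W)$ by at most $1$.
* If $W$ is a direct sum of spaces supported on the parts of a partition of $\Omega$, then $e_Z(W)$ is the sum of the corresponding quantities on the parts.

For $\Omega=\{0,1\}^K$, let $W_j$ be the space of polynomials of degree at most $j$. Define the **robust degree** of $Z$ by
$$\Delta(Z)=2^{-K}\sum_{j=0}^Ke_Z(W_j).$$

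**Lemma 4.** *(a) $\Delta(Z)\le\deg_p1_Z$.*

*(b) If $Z$ and $Z'$ differ in at most $\theta2^K$ points, then $|\Delta(Z)-\Delta(Z')|\le3\sqrt{\theta K}$. In particular $\Delta(Z)\le3\sqrt K$.*

*Proof.* (a) Let $d=\deg_p1_Z$. Then $1_ZW_j\oplus(1-1_Z)W_j\subseteq W_{j+d}$, so $e_Z(W_j)\le\dim W_{j+d}-\dim W_j$. Sum over $j$.

(b) We may assume $K\ge1$. By Hoeffding's inequality, both $2^{-K}e_Z(W_j)$ and $2^{-K}e_{Z'}(W_j)$ lie in $[0,e^{-2(j-K/2)^2/K}]$. They also differ by at most $\theta$. Hence they differ by at most $\sqrt\theta\,e^{-(j-K/2)^2/K}$. The sum of this over $j$ is at most $\sqrt\theta(1+\sqrt{\pi K})\le3\sqrt{\theta K}$. For the last assertion take $Z'=\emptyset$. ∎

### Subadditivity

Let $\Omega$ now be the set of $K\times r$ matrices with entries in $\{0,1\}$. For $y\in\Omega$ define two kinds of subcube.

* $C_l(y)$ is the set of matrices that agree with $y$ outside column $l$. It is a cube of dimension $K$.
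* $C_*(y)$ is the set of matrices obtained from $y$ by replacing each constant row by either $\mathbf 0$ or $\mathbf 1$, and keeping the other rows. It is a cube whose dimension is the number of constant rows of $y$.

Each of these families partitions $\Omega$. Below, $\Delta(Z\cap C)$ is computed inside the cube $C$.

**Lemma 5.** *For every $Z\subseteq\Omega$,*
$$\mathbb E_{y\in\Omega}\,\Delta(Z\cap C_*(y))\le\sum_{l=1}^r\mathbb E_{y\in\Omega}\,\Delta(Z\cap C_l(y)).$$

*Proof.* Given a basis of $\mathbb F^\Omega$ and an integer weight function $w$ on it, let $W_j(w)$ be the span of the basis elements of weight at most $j$. Put
$$\mathcal E(w)=\sum_{j\in\mathbb Z}e_Z(W_j(w)).$$

For $A\subseteq\Omega$, let $m_A(w)$ be the least total weight of a subfamily that restricts to a basis of $\mathbb F^A$. The greedy algorithm gives
$$m_A(w)=\sum_jj\,\big(\dim W_j(w)|_A-\dim W_{j-1}(w)|_A\big).$$
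Summation by parts then gives $\mathcal E(w)=m_\Omega(w)-m_Z(w)-m_{\Omega\setminus Z}(w)$. The function $m_\Omega$ is linear in $w$, and each $m_A$ is a minimum of linear functions. So for two weights on the same basis,
$$\mathcal E(w+w')\le\mathcal E(w)+\mathcal E(w').\tag{1}$$
Also, $\mathcal E(w)=0$ if every $W_j(w)$ is an ideal.

*First basis.* Take the multilinear monomials. Let $w_l$ be the degree in the variables of column $l$. Then $W_j(w_l)$ is the direct sum of the spaces of polynomials of degree at most $j$ on the cubes $C_l$. Thus
$$\mathcal E(w_l)=|\Omega|\ \mathbb E_y\Delta(Z\cap C_l(y)).$$

Let $w$ be the number of rows that a monomial involves. The weight $w-\sum_lw_l$ never increases when a monomial is multiplied by a variable. So all its spaces $W_j$ are ideals, and (1) gives $\mathcal E(w)\le\sum_l\mathcal E(w_l)$.

*Second basis.* For one row, take the constant $1$ and the point indicators $\delta_a$ with $a\in\{0,1\}^r\setminus\{\mathbf0\}$. Form the tensor product basis over all rows.

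Let $w'$ count the nonconstant factors. Both $W_j(w')$ and $W_j(w)$ equal the span of the functions that depend on at most $j$ rows. So $\mathcal E(w')=\mathcal E(w)$.

Let $w''$ count the factors equal to $\delta_{\mathbf1}$. Then $W_{-j}(w''-w')$ is spanned by the basis elements with at least $j$ factors $\delta_a$, $a\ne\mathbf0,\mathbf1$. These are supported on the matrices with at least $j$ nonconstant rows, and they are as numerous as those matrices. Hence they span an ideal. By (1), $\mathcal E(w'')\le\mathcal E(w')$.

Finally, replace $1$ by $\delta_{\mathbf0}+\delta_{\mathbf1}=1-\sum_{a\neq\mathbf0,\mathbf1}\delta_a$ in each row. This does not change the span of the weight-zero factors, so it does not change $W_j(w'')$. The new basis consists of the monomials on the cubes $C_*$, extended by zero, and $w''$ is their degree. Therefore $\mathcal E(w'')=|\Omega|\,\mathbb E_y\Delta(Z\cap C_*(y))$. ∎

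### Symmetric sets

The next lemma is a version for $\Delta$ of Hegedűs's lemma [H] and of its robust form due to Srinivasan [Sr]. We write $|y|=\sum_iy_i$ and $y^T=\prod_{i\in T}y_i$.

**Lemma 6.** *Let $s$ be a power of $p$ with $4s^2\le K$, and let $k=\lfloor K/2\rfloor$. Let $A\subseteq\mathbb Z$ and $Z=\{y\in\{0,1\}^K:|y|\in A\}$. Let $\Gamma$ be the number of integers $x\in[k-s,k)$ with $1_A(x)\ne1_A(x+s)$. Then $\Delta(Z)\gg\Gamma^2/\sqrt K$.*

*Proof.* Call $T\subseteq\{1,\dots,K\}$ a *ballot set* if $|T\cap\{1,\dots,i\}|\le i/2$ for all $i$. We use the following known fact [HR].

> The monomials $y^T$, with $T$ a ballot set and $|T|\le\min(x,K-x)$, form a basis of the functions on the slice $|y|=x$.

Here is a proof by induction on $K$. The cases $x=0,K$ are trivial. Otherwise put $j_0=\min(x,K-1-x)$ and $j_1=\min(x-1,K-x)$. Let $U_j$ be the span of the ballot monomials of degree at most $j$ in $K-1$ variables. The monomials in the statement span the polynomials $g+y_Kg'$ with $g\in U_{\max(j_0,j_1)}$ and $g'\in U_{\min(j_0,j_1)}$. By induction this space has dimension $\binom{K-1}x+\binom{K-1}{x-1}=\binom Kx$.

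Suppose $g+y_Kg'$ vanishes on the slice. Then $g$ vanishes on slice $x$, and $g+g'$ on slice $x-1$, of $\{0,1\}^{K-1}$. If $j_0\ge j_1$, induction gives $g=0$ and then $g'=0$. If $j_1>j_0$, it gives $g+g'=0$, so $g\in U_{j_0}$, and again $g=g'=0$. This proves the fact.

From now on $T$ ranges over ballot sets. Let $J_T=\{|T|,\dots,K-|T|\}$. By the fact, the functions $y^T1_{|y|=x}$ with $x\in J_T$ form a basis of the functions on the cube. Moreover, for any $\rho:\mathbb Z_{\ge0}\to\mathbb F$,
$$y^T\rho(|y|)=\sum_{x\in J_T}\rho(x)\,y^T1_{|y|=x}+(\text{a combination of basis elements with }|T'|<|T|).\tag2$$
Indeed, any slice $x\notin J_T$ has $\min(x,K-x)<|T|$.

Let $R_l$ be the span of the functions $x\mapsto\binom xi$ with $0\le i<l$, so $R_l=0$ for $l\le0$. For $l\geq0$ this is the kernel of the $l$-th power of the difference operator. It follows that $\dim R_l|_J=\min(l,|J|)$ on any interval $J$. Since $s$ is a power of $p$, it also follows that $R_s$ is the space of $s$-periodic functions.

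The function $\binom{|y|}i$ has degree $i$, so $y^T\rho(|y|)\in W_j$ whenever $\rho\in R_{j-|T|+1}$. The triangular form of (2) now gives
$$\dim W_j|_Z\ge\sum_T\dim R_{j-|T|+1}|_{J_T\cap A},$$
and likewise for the complement of $Z$. On the other hand,
$$\sum_T\dim R_{j-|T|+1}|_{J_T}=\#\{(T,x):x\in J_T,\ x\le j\}=\sum_{x\le j}\binom Kx=\dim W_j .$$
Consequently $2^K\Delta(Z)\ge\sum_T\sum_lg_T(l)$, where
$$g_T(l)=\dim R_l|_{J_T\cap A}+\dim R_l|_{J_T\setminus A}-\dim R_l|_{J_T}\ge0 .$$

Suppose $|T|\le k-s$. Then $J_T\supseteq\{k-s,\dots,k+s\}$. The number $g_T(s)$ counts the classes modulo $s$ that meet both $J_T\cap A$ and $J_T\setminus A$, so $g_T(s)\ge\Gamma$. Also $g_T(l+1)\ge g_T(l)-1$ for every $l$. Hence $\sum_lg_T(l)\ge\Gamma^2/2$.

There are $\binom K{k-s}\gg2^K/\sqrt K$ such sets $T$, and the lemma follows. ∎

### Complex-valued functions

Let $\Pi=\{z:\operatorname{Re}(\omega z)>t\}$ be a random half-plane, where $\omega$ is uniform on the unit circle and $t$ is independent and uniform on $[-1,1]$. For $z,z'\in\mathbb D$,
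$$\Pr[1_\Pi(z)\ne1_\Pi(z')]=|z-z'|/\pi.\tag3$$
For $\phi:\{0,1\}^K\to\mathbb D$, define $\Delta(\phi)=\mathbb E_\Pi\,\Delta(\phi^{-1}(\Pi))$. The law of $\Pi$ is invariant under rotations. So Lemma 4(b) and Jensen's inequality give, for every $\sigma$ with $|\sigma|=1$,
$$|\Delta(\phi)-\Delta(\phi')|\le3\sqrt{K\,\mathbb E_y|\phi(y)-\sigma\phi'(y)|}.\tag4$$

## 3. Ranks of low-degree matrices

Smolensky [S1] showed that low-degree polynomials cannot detect a sum modulo $b$. We need the same statement for the rank of a matrix of such polynomials, of arbitrary size.

For a prime $b\neq p$ and $a\in\mathbb Z/b$, let $\Sigma_a=\{x\in(\mathbb Z/b)^M:\sum_ix_i=a\}$.

**Lemma 7.** *Let $M\ge2$ and $d\ge1$. For $x\in(\mathbb Z/b)^M$, let $A(x)$ be a $k'\times k$ matrix over $\mathbb F$. Suppose each entry is a sum of functions that each depend on at most $d$ coordinates of $x$. Then for every $a$,*
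$$\big|\mathbb E_{x\in\Sigma_a}\operatorname{rank}A(x)-\mathbb E_{x\in\Sigma_0}\operatorname{rank}A(x)\big|\ll k\theta,\qquad\text{where }\theta=\frac{d\log(bM)}{\sqrt M}.$$

*Proof.* We may assume $\theta$ is small. Call the cosets of $\langle(1,\dots,1)\rangle$ in $(\mathbb Z/b)^M$ *lines*. We first construct sets $\mathcal D'\subseteq\mathcal D$ with three properties:

* $\mathcal D$ contains exactly one point of each line;
* $|\mathcal D\setminus\mathcal D'|\ll\theta b^{M-1}$;
* changing at most $d$ coordinates of a point of $\mathcal D'$ gives a point of $\mathcal D$.

Take independent standard Gaussians $g_i(u)$ for $i\le M$ and $u\in\mathbb Z/b$. Put
$$\psi(\xi)=M^{-1/2}\sum_ig_i(\xi_i),\qquad T=2\sqrt{\log(bM)},\qquad\beta=4dT/\sqrt M .$$
Thus $\beta T=16\theta$ and $\beta\le T$. Call $\xi$ *dominant* if $\psi(\xi)>\psi(\xi')+\beta$ for every other point $\xi'$ of its line.

The $b$ values of $\psi$ on a line are independent standard Gaussians. On $(-\infty,T]$, the density of $\psi(\xi)-\beta$ is at least $e^{-\beta T-\beta^2/2}$ times that of $\psi(\xi)$. Summing over the points of a given line, the probability that it contains a dominant point is at least
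$$e^{-\beta T-\beta^2/2}\,\Pr\Big[\max_{\text{line}}\psi\le T\Big]\ge e^{-24\theta}\big(1-be^{-T^2/2}\big)=1-O(\theta).$$
Also, all $|g_i(u)|\le T$ except with probability at most $bMe^{-T^2/2}=(bM)^{-1}\ll\theta$.

We can therefore fix an outcome in which all $|g_i(u)|\le T$ and all but an $O(\theta)$ fraction of the lines contain a dominant point. Let $\mathcal D$ consist of one maximizer of $\psi$ on each line, and let $\mathcal D'$ be the set of dominant points. Changing $d$ coordinates of any point changes $\psi$ by at most $\beta/2$. This gives the third property.

Let $\zeta\in\mathbb F$ be a primitive $b$-th root of unity. Let $V$ and $V'$ be the spans of the characters $x\mapsto\zeta^{\xi\cdot x}$ with $\xi\in\mathcal D$ and $\xi\in\mathcal D'$ respectively. Each entry of $A$ is a combination of characters whose frequencies have at most $d$ nonzero coordinates. So multiplication by $A$ maps $(V')^k$ into $V^{k'}$. Let $\rho$ be the rank of this map.

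For each $a$, restriction is an isomorphism $V\to\mathbb F^{\Sigma_a}$, because the lines index the characters of $\Sigma_0$. Under this isomorphism, our map becomes the restriction of $\bigoplus_{x\in\Sigma_a}A(x)$ to a subspace of codimension $k|\mathcal D\setminus\mathcal D'|$. Hence
$$\rho\le\sum_{x\in\Sigma_a}\operatorname{rank}A(x)\le\rho+O(k\theta b^{M-1}).$$
Since $\rho$ does not depend on $a$, the lemma follows. ∎

## 4. Multiplicative invariance forces periodicity

From now on $N\to\infty$. Terms $o(1)$ may depend on the fixed parameters $p,\delta,\varepsilon$ and are uniform in everything else. Constants implied by $O$ and $\ll$ are absolute unless indicated.

Call $G:\mathbb Z\to\mathbb D$ **$D$-simple** if, for every $a\in\mathbb Z$ and every set $\Pi\subseteq\mathbb C$, there is a random Boolean function $R$ on $\{0,1\}^N$ with $\deg_pR\le D$ and
$$\Pr\big[R(z)\ne1_\Pi(G(a+z))\big]\le1/N\qquad\text{for each }0\le z<2^N .$$
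Let $\mathcal P(P)$ denote the set of primes in $(P,\,P+P/\log N]$.

**Proposition 8.** *Fix $\varepsilon>0$. Suppose that $Y\ge2^{N/2}$, that $D\ge\log N$ is an integer, and that $D^{10}\le\log_2P\le N^{1/10}$. Let $G$ be $D$-simple. Let $\mathcal Q\subseteq\mathcal P(P)$ satisfy $|\mathcal Q|\ge\frac23|\mathcal P(P)|$, and suppose that*
$$\min_{|\sigma|=1}\mathbb E_{n\le Y/P}|G(bn)-\sigma G(b'n)|\le\varepsilon\qquad\text{for all }b,b'\in\mathcal Q.\tag5$$
*Put $q=(2p)^{3D^9+1}$. Then, for large $N$ and every multiple $v$ of $q$ with $0\le v\le P$,*
$$\mathbb E_{n\le Y}|G(n+v)-G(n)|\ll_p\varepsilon^{1/4}.$$

*Proof.* Put $K=D^3$. A *system* is a vector $\mathbf h\in\mathbb Z^K$ with entries of absolute value at most $2^{\sqrt N}$. All vectors constructed below have entries of size $2^{O(K\log P)}$, and $K\log P\le N^{0.13}$, so they are systems. Define
$$\Phi_{\mathbf h}(n)=\Delta\big(y\mapsto G(n+y\cdot\mathbf h)\big),\qquad\mathcal N(\mathbf h)=\mathbb E_{n\le Y}\Phi_{\mathbf h}(n).$$

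We will often translate $n$ by at most $2^{N^{0.9}}$. For a function bounded by $3\sqrt K$, this changes an average over $n\le Y$ or $n\le Y/P$ by $o(1)$. For example, the substitution $y_i\mapsto1-y_i$ gives $\mathcal N(-\mathbf h)=\mathcal N(\mathbf h)+o(1)$.

Call $\mathbf h$ *good* if both $\mathcal N(\mathbf h)$ and $\mathcal N(-\mathbf h)$ are at most $4\sqrt{\varepsilon K}$.

**Step 1: disjoint systems.** Call a system $\mathbf t$ *disjoint* if its entries are nonnegative and no two of them have a binary digit $1$ in the same position. Each digit of $y\cdot\mathbf t$ is then either $0$ or one of the $y_i$.

Since $G$ is $D$-simple, the function $y\mapsto1_\Pi(G(n+y\cdot\mathbf t))$ agrees with a Boolean function of degree at most $D$ outside a fraction $1/N$ of the cube. By Lemma 4,
$$\mathcal N(\mathbf t)\le D+3\sqrt{K/N}=o(\sqrt K).\tag6$$
In particular, disjoint systems are good.

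**Step 2: restriction to multiples of a prime.** We claim that for every system $\mathbf h$ and every $b\in\mathcal P(P)$,
$$\mathbb E_{n\le Y/P}\,\Phi_{\mathbf h}(bn)=\mathcal N(\mathbf h)+o(\sqrt K).\tag7$$

Let $M=\lfloor N^{3/4}\rfloor$ and $L=\lceil\log_2b\rceil$. For $x\in(\mathbb Z/b)^M$, put $z(x)=\sum_{i=1}^Mz_i2^{(i-1)L}$, where $0\le z_i<b$ and $z_i2^{(i-1)L}\equiv x_i\pmod b$. Then $z(x)<2^{N^{0.9}}$ and $z(x)\equiv\sum_ix_i\pmod b$. Each digit of $z(x)$ depends on at most one coordinate of $x$.

Fix $n$, a half-plane $\Pi$, and $0\le j\le K$. Let
$$Z(x)=\{y\in\{0,1\}^K:G(bn+z(x)+y\cdot\mathbf h)\in\Pi\}.$$
Then $\dim W_j|_{Z(x)}$ is the rank of the matrix with entries $1_{Z(x)}(y)\,y^T$. Its rows are indexed by $y$ and its columns by all sets $T$ with $|T|\le j$.

For each $y$, replace $1_{Z(x)}(y)$ by $R_y(z(x))$, where $R_y$ comes from $D$-simplicity at the point $bn+y\cdot\mathbf h$. For each $x$, the expected number of rows that change is at most $2^K/N$. Lemma 7 applies to the new matrix, with $d=D$ and $k\le2^K$.

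Argue in the same way for the complement of $Z(x)$, sum over $j$, and average over $\Pi$. For every $0\le a<b$ this gives
$$\big|\mathbb E_{x\in\Sigma_a}\Phi_{\mathbf h}(bn+z(x))-\mathbb E_{x\in\Sigma_0}\Phi_{\mathbf h}(bn+z(x))\big|\ll\frac KN+\frac{KD\log(bM)}{\sqrt M}=o(1),$$
because $KD\le N^{0.04}$ and $\log(bM)\ll N^{0.1}$. Averaging over $n\le Y/P$ and translating $n$, we obtain
$$\mathbb E_{n\le Y/P}\,\Phi_{\mathbf h}(bn+a)=\mathbb E_{n\le Y/P}\,\Phi_{\mathbf h}(bn)+o(1).$$
Now average over $a$. Since $b/P=1+o(1)$ and $\Phi_{\mathbf h}\le3\sqrt K$, this proves (7).

Combining (4), (5) and (7) with Jensen's inequality, we get
$$|\mathcal N(b\mathbf k)-\mathcal N(b'\mathbf k)|\le3\sqrt{\varepsilon K}+o(\sqrt K)\qquad(b,b'\in\mathcal Q)\tag8$$
whenever $\mathbf k$, $b\mathbf k$ and $b'\mathbf k$ are systems.

**Step 3: sums of primes from $\mathcal Q$.** We claim that every even integer in $[0,2P^2]$ is a sum of $O(1)$ terms $\pm2^jb$ with $b\in\mathcal Q$ and $1\le2^j\le P^2$. The argument is of Schnirelmann's type.

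Put $H=P/\log N$ and $S=\mathcal Q-\mathcal Q$. The prime number theorem gives $|\mathcal Q|\gg H/\log P$. By (S) and the bound $\sum_{k\le H}(k/\varphi(k))^2\ll H$, the equation $b_1-b_2=b_3-b_4$ has $\ll|\mathcal Q|^4/H$ solutions in $\mathcal Q$. By Cauchy–Schwarz, $|S|\gg H$.

It follows that $g=\gcd S$ is bounded, and it is even. All of $\mathcal Q$ lies in one class modulo $g$. As $\mathcal Q$ contains two thirds of $\mathcal P(P)$, the prime number theorem in progressions forces $g=2$.

Let $s_0=\max S$, so $H\ll s_0\le H$. The image of $S$ in $\mathbb Z/s_0$ is symmetric, contains $0$, and has $\gg s_0$ elements. In its Cayley graph, the balls of radius one about every third vertex of a shortest path are disjoint. So the component of $0$, which is $2\mathbb Z/s_0\mathbb Z$, has bounded diameter. After adding $O(1)$ copies of $\pm s_0$, we see that every even integer in $[0,H]$ is a sum of $O(1)$ elements of $S$.

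Given an even integer in $[0,2P^2]$, expand half of it in a base $2^m\in[\sqrt P,2\sqrt P)$. There are at most five digits, and twice each digit is at most $H$. The claim follows.

**Step 4: multiples of disjoint systems.** Let $\mathbf t$ be a disjoint system with entries at most $P$, and let $u\in[0,P]$ be even. We claim that $u\mathbf t$ is a sum of $O(1)$ good systems.

Fix $b_0\in\mathcal Q$ and put $L'=\lceil\log_2(2P^2)\rceil$. For $1\le i\le K$, choose $0\le x_i<b_0$ so that $b_0$ divides
$$\tau_i=t_i+x_i2^{iL'}.$$
The system $\boldsymbol\tau$ is disjoint, and so is $2^j\boldsymbol\tau$. Apply (8) with $\mathbf k=2^j\boldsymbol\tau/b_0$ and $b'=b_0$, and use (6). This shows that $\pm2^jb\,\boldsymbol\tau/b_0$ is good for all $b\in\mathcal Q$ and $1\le2^j\le P^2$.

Step 3, applied to $ub_0$, now writes $u\boldsymbol\tau$ as a sum of $O(1)$ good systems. Finally, $u\boldsymbol\tau-u\mathbf t=(ux_i2^{iL'})_i$ is disjoint, because $ux_i<2^{L'}$. This proves the claim.

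**Step 5: constant systems.** We adapt the usual reduction of counting to multiplication [FSS]. Put $\alpha_i=2Ki^2+i$ for $1\le i\le K$, and put $E=3K^3=3D^9$. Then $1\le\alpha_i\le E$.

The differences $\alpha_i-\alpha_j$ with $i\ne j$ are all distinct. Indeed, reduction modulo $2K$ determines $i-j$, and the difference then determines $i+j$. Hence the systems with entries
$$t_i=2^{\alpha_i}\qquad\text{and}\qquad t_i'=\sum_{j\ne i}2^{E+\alpha_i-\alpha_j}$$
are both disjoint. Their entries are at most $2^{2E}\le P$. With $a=\sum_j2^{E-\alpha_j}<2^E$, we have
$$at_i-t_i'=2^E\qquad\text{for every }i .$$

Let $w=u2^E\le P$ with $u\ge0$ even. Then $(w,\dots,w)=(ua)\mathbf t-u\mathbf t'$, so Step 4 gives
$$(w,\dots,w)=\mathbf h^{(1)}+\dots+\mathbf h^{(r)}$$
with every $\mathbf h^{(l)}$ good. By padding with zero systems, we may take $r$ to be a fixed absolute constant.

**Step 6: conclusion.** For each $n$ and $\Pi$, apply Lemma 5 to the set of matrices $y$ with
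$$G\Big(n+\sum_{i,l}y_{il}h^{(l)}_i\Big)\in\Pi ,$$
and average over $n\le Y$ and $\Pi$. After translating $n$, the right side of Lemma 5 becomes $\sum_l\mathcal N(\mathbf h^{(l)})+o(1)$.

On a cube $C_*$ of dimension $K'$, our function has the form
$$\phi_{n',K'}(y)=G(n'+w|y|),\qquad y\in\{0,1\}^{K'},$$
where $n'$ is a translate of $n$. The dimension $K'$ is binomial with mean $2^{1-r}K$, so $K'\ge2^{-r}K$ with probability $1-o(1)$. Thus there is some $K'\in[2^{-r}K,K]$ with
$$\mathbb E_{n\le Y}\,\Delta(\phi_{n,K'})\le5r\sqrt{\varepsilon K}.\tag9$$

Let $s$ be the largest power of $p$ with $4s^2\le2^{-r}K$. Then $s\gg_p\sqrt K$, and $s$ does not depend on $w$. Put $\gamma=\mathbb E_{n\le Y}|G(n+sw)-G(n)|$.

Apply Lemma 6 in dimension $K'$ with $A=\{x:G(n+wx)\in\Pi\}$. By (3), the mean of $\Gamma$ over $n$ and $\Pi$ is $s(\gamma/\pi+o(1))$. By Jensen's inequality and (9),
$$\frac{s^2(\gamma/\pi+o(1))^2}{\sqrt K}\ll\sqrt{\varepsilon K}.$$
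Hence $\gamma\ll_p\varepsilon^{1/4}$ for large $N$.

Finally, $s2^{E+1}$ divides $q=(2p)^{E+1}$. So every multiple $v\in[0,P]$ of $q$ equals $sw$ for some $w$ as in Step 5. ∎

## 5. Proof of Theorem 3

We first check that averages of dilates of $F$ are simple.

**Lemma 9.** *Let $J$ be fixed, let $d,L\ge1$ be integers, and suppose $\deg_pF\le d$. Let $G(n)=\frac1J\sum_{i=1}^Jc_iF(a_in)$, with $|c_i|\le1$ and integers $1\le a_i\le2^L$. Then for large $N$, $G$ is $D$-simple for some $D\le dL(\log N)^{O(1)}$.*

*Proof.* Cut the digits of $z$ into blocks of length $L$. Write $z=z'+z''$, where $z'$ contains the even-numbered blocks and $z''$ the odd-numbered ones. A block multiplied by $a_i$ has at most $2L$ digits. So each digit of $a_iz'$ or $a_iz''$ depends on a single block of $z$, and has degree at most $L$.

For fixed $a$, the lowest $N$ digits of $a_i(a+z)=a_ia+a_iz'+a_iz''$ are obtained by adding three numbers modulo $2^N$. This can be done by a constant-depth circuit of size $N^{O(1)}$. Apply (RS) with error $N^{-3}$ to each of the $JN$ output digits. The total error is at most $1/N$.

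The quantity $1_\Pi(G(a+z))$ is a Boolean function of the $J$ values $F(a_i(a+z))$, so it has degree at most $Jd$ in those digits. Composing the polynomials proves the lemma. ∎

Now let $\varepsilon>0$ be small in terms of $p$ and $\delta$. Put
$$J=\lceil\varepsilon^{-2}\rceil,\qquad c=\frac{40^{-J}}{20},\qquad m_k=N^{40^kc}\quad(0\le k\le J).$$
Thus $m_0=N^c$, $m_{k+1}=m_k^{40}$ and $m_J^2=N^{1/10}$. Let $f$ and $F$ satisfy the hypotheses of Theorem 3.

**Step 1: averaging over dilates.** Dilation by primes is the idea behind the Kátai–Bourgain–Sarnak–Ziegler criterion. The pigeonhole over scales below is in the spirit of Tao's entropy decrement argument.

Set $X_0=X$ and $F_0=F$. Suppose $k<J$, and that $X_k=X^{1-o(1)}$ and $F_k:\mathbb Z\to\mathbb D$ have been defined.

The sum of $1/b$ over the primes in $(2^{m_{k+1}},2^{m_{k+1}^2}]$ tends to infinity. Cover this range by consecutive intervals $(P,P+P/\log N]$. By (E), there is $P_{k+1}\in[2^{m_{k+1}},2^{m_{k+1}^2}]$ such that, with $X_{k+1}=X_k/P_{k+1}$,
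$$\mathbb E_{b\in\mathcal P(P_{k+1})}\big|\mathbb E_{n\le X_{k+1}}a(bn)-\mathbb E_{n\le X_k}a(n)\big|=o(1)\tag{10}$$
for both $a=fF_k$ and $a=|F_k|^2$. Here we used that $b=(1+o(1))P_{k+1}$. Note that $X_{k+1}=X^{1-o(1)}$. Define
$$F_{k+1}(n)=\mathbb E_{b\in\mathcal P(P_{k+1})}\,f(b)F_k(bn).$$

We have $f(b)f(n)=f(bn)$ unless $b\mid n$. So (10) gives, by induction,
$$|\mathbb E_{n\le X_k}f(n)F_k(n)|\ge\delta-o(1)\qquad(0\le k\le J).\tag{11}$$

**Step 2: energy decrement.** The numbers $I_k=\mathbb E_{n\le X_k}|F_k(n)|^2$ lie in $[0,1]$. Hence some $k<J$ satisfies $I_k-I_{k+1}\le\varepsilon^2$. Fix this $k$, and write $Y=X_k$ and $P=P_{k+1}$. Below, $b$ ranges over $\mathcal P(P)$, and norms and inner products use the average over $n\le Y/P$.

By the definition of $F_{k+1}$,
$$\mathbb E_b|\langle F_k(b\,\cdot),F_{k+1}\rangle|\ge\big|\mathbb E_bf(b)\langle F_k(b\,\cdot),F_{k+1}\rangle\big|=I_{k+1}.$$
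Choose $\sigma_b$ of modulus one with $\langle F_k(b\,\cdot),\sigma_bF_{k+1}\rangle\ge0$. Expanding the square and using (10),
$$\mathbb E_b\|F_k(b\,\cdot)-\sigma_bF_{k+1}\|_2^2\le I_k-I_{k+1}+o(1)\le\varepsilon^2+o(1).\tag{12}$$

**Step 3: sampling.** The function $F_k$ is an average of functions
$$n\mapsto f(b_1)\cdots f(b_k)\,F(b_1\cdots b_kn),\qquad b_1\cdots b_k\le2^{2m_k^2}.$$
Let $G$ be the mean of $J$ independent samples from this average. For each $n$, the expectation of $|G(n)-F_k(n)|$ is at most $J^{-1/2}\le\varepsilon$. So we can fix $G$ with
$$\mathbb E_{n\le Y}|G(n)-F_k(n)|+\mathbb E_b\|G(b\,\cdot)-F_k(b\,\cdot)\|_1\le2\varepsilon.\tag{13}$$

By Lemma 9, $G$ is $D$-simple with $D=\lfloor m_k^4\rfloor$. Also $D^{10}\le m_{k+1}\le\log_2P\le N^{1/10}$.

By (12) and (13), $\mathbb E_b\|G(b\,\cdot)-\sigma_bF_{k+1}\|_1\le4\varepsilon$ for large $N$. By Markov's inequality, this norm is at most $12\varepsilon$ for a set $\mathcal Q$ containing at least two thirds of $\mathcal P(P)$. Thus (5) holds with $24\varepsilon$ in place of $\varepsilon$, and Proposition 8 applies.

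**Step 4: short progressions.** Let $q$ be the modulus from Proposition 8. Since $\log q\ll_pD^9=o(\log P)$, the integer $U=\lfloor P/q\rfloor$ tends to infinity. The proposition gives
$$\begin{aligned}\mathbb E_{n\le Y}f(n)G(n)&=\mathbb E_{n\le Y}\mathbb E_{u\le U}f(n+qu)G(n+qu)+o(1)\\&=\mathbb E_{n\le Y}\,G(n)\,\mathbb E_{u\le U}f(n+qu)+O_p(\varepsilon^{1/4}).\end{aligned}$$
If $\varepsilon$ is small enough in terms of $p$ and $\delta$, then (11) and (13) imply
$$\mathbb E_{n\le Y}\big|\mathbb E_{u\le U}f(n+qu)\big|\ge\delta/2.\tag{14}$$

**Step 5: reduced classes.** From here on, implied constants may depend on $p$ and $\delta$. Write $n=n_1n_2$, where every prime factor of $n_1$ divides $2p$ and $(n_2,2p)=1$. Choose $C$ so that the sum of $1/n_1$ over such $n_1>C$ is less than $\delta/8$. In (14), discard the $n$ with $n_1>C$ or $n\le\delta Y/8$.

For $n_1\le C$ and large $N$, the number $q'=q/n_1$ is an integer divisible by $2p$. Hence $f(n+qu)=f(n_1)f(n_2+q'u)$. By the pigeonhole principle and Cauchy–Schwarz, there are a value of $n_1$ and a number $Y'$ with $Y\ll Y'\le Y$ such that
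$$\sum_{\substack{Y'<n\le2Y'\\(n,q')=1}}\Big|\sum_{u\le U}f(n+q'u)\Big|^2\gg Y'U^2 .$$

Put $h=q'U$. For $x\in[n,n+q')$, the inner sum is the sum of $f$ over the class $n\bmod q'$ in $(x,x+h]$. Since $q'=o(Y')$, it follows that
$$\int_{Y'}^{2Y'}\sum_{\substack{a\bmod q'\\(a,q')=1}}\Big|\sum_{\substack{x<n\le x+h\\n\equiv a\ (q')}}f(n)\Big|^2dx\gg q'Y'U^2 .$$

Apply (KMT) with modulus $q'$ at scale $Y'$. Its main term has absolute value at most $|\mathfrak m|h/\varphi(q')\le3|\mathfrak m|U$. Therefore $|\mathfrak m|\gg1$. This is the conclusion of Theorem 3 with $X'=3Y'$, because $q'\le P\le\exp(N^{1/10})$.

If $f$ is real-valued, the last sentence of (KMT) lets us take $t=0$ and $\chi$ real. The modulus $q'$ has the same prime factors as $2p$, so a real character modulo $q'$ coincides with a real character modulo $8p$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* By Theorem 3, it suffices to show that $\sum_{n\le X'}f(n)\chi(n)=o(X')$ for every $\chi\bmod8p$, uniformly for $X'\ge X^{0.9}$. For the Möbius and Liouville functions, this is the prime number theorem in progressions. For the Legendre symbol, $f\chi$ is a nonprincipal character modulo $8pX$, and the Pólya–Vinogradov inequality bounds the sum by $O_p(\sqrt X\log X)$. ∎

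*Proof of Corollary 2.*

1. Each level set of $Q$ has indicator $1-(Q-a)^{p-1}$, of degree $N^{o(1)}$. Apply Theorem 1 to each of the $p$ level sets.

2. Fix $0<\delta\le\frac12$. By (RS), $C$ agrees with a Boolean function $F$ of degree $N^{o(1)}$ on all but $\delta X$ of the integers $n\le X$. Apply Theorem 1 to $F$ and $1-F$, and let $\delta\to0$.

3. Modulo $2$, addition and multiplication gates become parity and AND gates. Apply part 2 with $p=2$.

4. Let $x^T$ be the leading monomial of $Q$ in a graded monomial order. The derivatives of $Q$ with respect to the subsets of $T$ have distinct leading monomials. So they span a space of dimension $2^{\deg Q}$, which forces $\deg Q\le N^{o(1)}$. Apply part 1 with $p=2$. ∎

## References

[B] J. Bourgain, *Möbius–Walsh correlation bounds and an estimate of Mauduit and Rivat*, J. Anal. Math. 119 (2013).

[BL] P.-Y. Bienvenu and T. H. Lê, *Linear and quadratic uniformity of the Möbius function over $\mathbb F_q[t]$*, arXiv:1711.05358.

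[E] P. D. T. A. Elliott, *Probabilistic Number Theory I*, Springer, 1979.

[FF] *Möbius function is strongly orthogonal to polynomial phases over $\mathbb F_p[t]$*, arXiv:2512.17633.

[FSS] M. Furst, J. Saxe and M. Sipser, *Parity, circuits, and the polynomial-time hierarchy*, Math. Systems Theory 17 (1984).

[G] B. Green, *On (not) computing the Möbius function using bounded depth circuits*, Combin. Probab. Comput. 21 (2012).

[H] G. Hegedűs, *Balancing sets of vectors*, Studia Sci. Math. Hungar. 47 (2010).

[HR] G. Hegedűs and L. Rónyai, *Gröbner bases for complete uniform families*, J. Algebraic Combin. 17 (2003).

[KKV] G. Kalai, M. Kumar and B. L. Volk, *Möbius-pseudorandomness for algebraic circuits*, arXiv:2611.21201.

[KMT] O. Klurman, A. P. Mangerel and J. Teräväinen, *Multiplicative functions in short arithmetic progressions*, Proc. London Math. Soc. 127 (2023), arXiv:1909.12280.

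[Ko] J. Konieczny, *Möbius orthogonality for $q$-semimultiplicative sequences*, arXiv:1808.06196.

[Me] L. Mérai, *Rudin–Shapiro function along irreducible polynomials over finite fields*, arXiv preprint, November 2024.

[Mei] Meilin, *Orthogonality of the Möbius function to polynomials with applications to linear equations in primes over $\mathbb F_p[x]$*, arXiv:2402.02480.

[MR1] C. Mauduit and J. Rivat, *Sur un problème de Gelfond: la somme des chiffres des nombres premiers*, Ann. of Math. 171 (2010).

[MR2] C. Mauduit and J. Rivat, *Prime numbers along Rudin–Shapiro sequences*, J. Eur. Math. Soc. 17 (2015).

[Mü] C. Müllner, *Automatic sequences fulfill the Sarnak conjecture*, Duke Math. J. 166 (2017).

[MV] H. L. Montgomery and R. C. Vaughan, *Multiplicative Number Theory I*, Cambridge University Press, 2007.

[R] A. A. Razborov, *Lower bounds on the size of bounded depth circuits over a complete basis with logical addition*, Math. Notes 41 (1987).

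[S1] R. Smolensky, *Algebraic methods in the theory of lower bounds for Boolean circuit complexity*, STOC 1987.

[S2] R. Smolensky, *On representations by low-degree polynomials*, FOCS 1993.

[Sr] S. Srinivasan, *A robust version of Hegedűs's lemma, with applications*, arXiv:2202.04982.
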